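\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\sE}{\mathscr E}
\newcommand{\sH}{\mathscr H}
\newcommand{\sK}{\mathscr K}
\newcommand{\sN}{\mathscr N}
\newcommand{\sO}{\mathscr O}
\newcommand{\sP}{\mathscr P}
\newcommand{\sR}{\mathscr R}
\newcommand{\El}{\mathrm E}
\newcommand{\w}{\mathsf w}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}
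\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Stable Rost injectivity]{Stable Rost injectivity for groups of type $E_8$ over function fields of surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the function field of a surface over a finite field of characteristic greater than $7$ and $G$ a group of type $E_8$ over $F$, possibly anisotropic. We prove that two $G$-torsors with the same Rost invariant become isomorphic over every constant extension of $F$ of sufficiently large degree. The same holds for simply connected groups of type $^1\!E_6$ or $E_7$ with trivial Tits algebras. It follows that for these groups the Rost invariant is injective, and the Hasse principle holds, over function fields of surfaces over any infinite algebraic extension of such a finite field.
\end{abstract}

\maketitle

\section{Introduction}

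Let $G$ be an absolutely simple simply connected group over a field $F$ and
$$R_G : H^1(F,G)\to H^3(F,\Q/\Z(2))$$
its Rost invariant. If $G$ is quasi-split of exceptional type other than $E_8$, then $R_G$ has trivial kernel over every field (\cite{Ga}, \cite{Ch}). Over function fields of curves over local fields of good residue characteristic, $R_G$ has trivial kernel for quasi-split groups (\cite{CTPS}) and is injective for classical groups (\cite{Pr}, \cite{PPS}, \cite{PS}). These results rest on patching over a complete base.

Parimala and Suresh (\cite[\S 1]{PS}) ask whether $R_G$ has trivial kernel over the function field of a surface over a finite field. No complete base is available here. When the ground field is algebraically closed, de Jong, He and Starr (\cite{dJHS}) proved that torsors under split simply connected groups are trivial; the case of $E_8$ completed the proof of Serre's Conjecture II for function fields of surfaces. Over a finite ground field the function field has cohomological dimension $3$, and it carries anisotropic groups of type $E_8$ (cf. \S\ref{local}). Their flag varieties have no rational points, so the method of (\cite{dJHS}) does not apply to them.

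We say that $G$ is {\it strongly inner of type $E$} if it is the twist of a split simply connected group $G_0$ of type $E_6$, $E_7$ or $E_8$ by a $G_0$-torsor. These are all the groups of type $E_8$, together with the simply connected groups of type $^1\!E_6$ or $E_7$ with trivial Tits algebras. For a finite field $\kappa$, let $\kappa_m$ be its extension of degree $m$. We prove the following.

\begin{theorem}[\ref{main}]
Let $F$ be the function field of a surface over a finite field $\kappa$ with char$(\kappa)>7$ and $G$ a strongly inner group of type $E$ over $F$. For $\zeta,\zeta'\in H^1(F,G)$ the following are equivalent.

i) $R_G(\zeta)=R_G(\zeta')$.

ii) $\zeta$ and $\zeta'$ agree over the completion of $F$ at every divisorial valuation.

iii) $\zeta$ and $\zeta'$ agree over $F\kappa_m$ for all sufficiently large $m$.

\noindent In particular a $G$-torsor has a zero-cycle of degree $1$ if and only if its Rost invariant vanishes.
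\end{theorem}

Over infinite ground fields no extension is needed.

\begin{theorem}[\ref{infinite}]
Let $p>7$ and $F$ the function field of a surface over an infinite algebraic extension of $\mathbb F_p$. Let $G$ be a strongly inner group of type $E$ over $F$. Then $R_G$ is injective and $G$-torsors satisfy the Hasse principle with respect to divisorial valuations. In particular groups of type $E_8$ over $F$ are classified by their Rost invariant.
\end{theorem}

Thus for these groups the question of (\cite{PS}) has a positive answer up to a constant extension. We are not able to remove this extension, and our bound on $m$ depends on the torsors. By Theorem 1.1, what remains of the question for these groups is exactly Serre's question whether a $G$-torsor over $F$ with a zero-cycle of degree $1$ has a rational point. We do not treat outer forms or nontrivial Tits algebras.

The idea of the proof is as follows. By (\cite{dJHS}), the variety $V$ of isomorphisms between two torsors has a point over a constant extension. We join the conjugates of such a point by a cycle of affine lines, which is a geometrically connected curve $Z_0$ over $\kappa$. We then extend this family of points of $V$ to the completion of a smooth surface along $Z_0$. The new base is geometrically irreducible, and the Lang--Weil estimates apply. The equality of Rost invariants allows us to extend the family locally. To extend it globally we construct enough rational curves on spaces of Hecke modifications.

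Obtaining irreducible families from connected Galois stable ones is a known device (cf. \cite{KT}). Our rational curves play the role of the teeth of the combs of (\cite{GHS}) and of the very twisting surfaces of (\cite{dJHS}); they are ruled by the minimal rational curves of (\cite{BF}). For related results on curves we refer to (\cite{Sta}) and (\cite{BS}).

The paper is organized as follows. In \S\ref{prelims} we collect some known results. In \S\ref{local} we treat complete fields and curves over local fields. In \S\ref{polygons} we construct the cycle of lines and its local extensions, and in \S\ref{loops} we show that these extensions have poles of a standard shape. The rational curves are constructed in \S\ref{flows} and used in \S\ref{patching} to patch the local extensions. The two theorems are proved in \S\ref{final}.

\section{Preliminaries}\label{prelims}

Throughout, $\kappa$ is a finite field of characteristic $p>7$, all rings are $\kappa$-algebras, and $G_0$ is a split simply connected group of type $E_6$, $E_7$ or $E_8$ over $\kappa$. The order of its Weyl group $W$ is prime to $p$. We write $R=R_{G_0}$; it takes values in $H^3(-,\mu_{60}^{\otimes 2})$.

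For a ring $B$, let $\St(B)$ be the Steinberg group of $G_0$, with generators $x_\alpha(b)$, and $\El(B)$ its image in $G_0(B)$. For an ideal $J$, let $\El(B,J)$ be the normal subgroup of $\El(B)$ generated by the $x_\alpha(J)$. The group $\El(B,J^2)$ is contained in the subgroup generated by the $x_\alpha(J)$ (\cite{Va2}). If $L$ is a field, $\St(L)$ is a central extension of $G_0(L)$ by $K_2(L)$, and $K_2(L)$ has central image in $\St(B)$ for every $L$-algebra $B$. We use two facts on $K_2$.

(K1) For a finite Galois extension $L'/L$ with group $\Gamma$, the boundary map from $H^1(\Gamma,G_0(L'))$ to $H^2(\Gamma,K_2(L'))$ factors through $R$ (\cite[Lemme 5]{Gi}).

(K2) For any field $L\supset\kappa$ and any finite extension $\kappa'/\kappa$, we have $H^1(\Gal(\kappa'/\kappa),K_2(L\otimes_\kappa\kappa'))=0$. Indeed $H^1(\Gal(k'/k),K_2(k'(Y))/K_2(k'))=0$ for a smooth geometrically integral $k$-variety $Y$ with a zero-cycle of degree $1$ (\cite[Theorem 1]{CT}, \cite[Theorem 5.8]{Su}). Over a finite field such a cycle exists and $K_2(k')=0$. Shapiro's lemma and a passage to the limit give (K2).

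We use the implicit function theorem in the following form (cf. \cite[\S I]{El}).

\begin{lemma}\label{newton}
Let $O$ be a ring which is complete for a non-zero-divisor $h$. Let $Y\subset\A^n$ be a closed subscheme over $O[1/h]$, $\xi:Y\to\A^d$ an \'etale morphism and $y\in Y(O[1/h])$. For every large $m$ there is an $N$ such that each point of $\xi(y)+h^NO^d$ has exactly one preimage in $y+h^mO^n$.
\end{lemma}

Let $\g$ be the Lie algebra of a form $G$ of $G_0$ and $(\ ,\ )$ the invariant form with $(e_\alpha,e_{-\alpha})=1$. We call $e\in\g$ {\it null} if it is zero or geometrically conjugate to a root vector. Then $\exp(e)\in G$ is defined and
\begin{equation}\label{Ad}
\Ad(\exp e)w=w+[e,w]-(e,w)e .
\end{equation}
The nonzero null vectors form a smooth orbit which spans $\g$, with tangent space $[\g,e]$ at $e$. Null lines form a flag variety of $G$. Two null vectors are {\it opposite} if their product is a unit; they then generate a subgroup $SL_2$.

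\begin{lemma}\label{bilinear}
Let $B$ be a bilinear form on $\g$, over an algebraically closed field, such that $B(e,w)=0$ whenever $e$ is null and $[e,w]=0$. Then $B(u,w)=\varphi([u,w])+\vartheta\cdot(u,w)$ for a unique $\varphi\in\g^\vee$ and a unique scalar $\vartheta$.
\end{lemma}

\begin{proof}
Let $Q$ be the quotient of the $G$-module $\g\otimes\g$ by the span of these $e\otimes w$. Its weights are roots or $0$. For a root $\gamma$, we claim that $Q_\gamma$ is spanned by $e_\gamma\otimes h_\gamma$. First, $e_\gamma\otimes h=0$ if $\gamma(h)=0$. If $\alpha+\beta=\gamma$, the null vector $e_\alpha+e_\gamma$ commutes with $e_\beta+h$ for some $h$ in the Cartan subalgebra, so $e_\alpha\otimes e_\beta=-e_\gamma\otimes h$. If $\langle\alpha,\gamma\rangle\geq0$, applying $e_{-\alpha}$ to $e_\alpha\otimes e_\gamma=0$ expresses $h_\alpha\otimes e_\gamma$ by the preceding vectors. This proves the claim.

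Hence the kernel of the bracket $Q\to\g$ has only the weight $0$, and $G$ acts trivially on it. Since $\g$ is a simple Weyl module, this kernel is a direct summand. The invariant bilinear forms on $\g$ are the multiples of $(\ ,\ )$, and the lemma follows.
\end{proof}

Let $X$ be a smooth curve over a field $k$ and $x$ a closed point with parameter $z$. Let $\sE$ be a torsor over $(X\setminus x)_B$ and $\mu$ a section of $\sE$ over $(B\otimes O_x)^\wedge[1/z]$. We say that the extension of $\sE$ to $X_B$ for which $\mu$ is a regular section at $x$ is obtained by {\it regluing by $\mu$}.

\section{Complete fields and curves over local fields}\label{local}

Recall that simply connected groups have trivial $H^1$ over local and global fields of characteristic $p$ (\cite{BT3}, \cite{Ha}).

\begin{prop}\label{complete}
Let $K\supset\kappa$ be a local or a global field and $L=K((\pi))$. Two $G_0$-torsors over $L$ which are split by an unramified extension and have the same Rost invariant are isomorphic.
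\end{prop}

\begin{proof}
For a nonempty set $J$ of vertices of the fundamental alcove, let $M_J$ be the reductive quotient of the corresponding parahoric subgroup. A torsor split by an unramified extension comes from $H^1(K,M_J)$ for some $J$ (\cite[3.12]{BT3}, \cite{Gi}). The Steinberg group and the tame symbol define a central extension $\tilde M_J$ of $M_J$ by $\G_m$. Up to sign, the residue of the Rost invariant is given by the boundary map $\partial_J:H^1(K,M_J)\to Br(K)$ (\cite[Th\'eor\`eme 4]{Gi}).

The cocharacter lattice of $\tilde M_J$ has the affine simple coroots $\alpha_j^\vee$ as a basis, and the central $\G_m$ is $\sum n_j\alpha_j^\vee$, where the $n_j$ are the marks of the affine diagram. So the derived group of $\tilde M_J$ is simply connected, the quotient is $\G_m^J$, and $\G_m$ maps to it by $(n_j)_{j\in J}$. Let $d_J$ be the gcd of these $n_j$. Inner forms of $\tilde M_J$ have trivial $H^1$, so $\partial_J$ is injective. Its image is killed by $d_J$. The derived group of $\tilde M_J$ meets $\G_m$ in $\mu_{d_J}$, and boundary maps of central isogenies of semisimple groups are surjective over $K$ (\cite{Th}). So the image of $\partial_J$ is the $d_J$-torsion of $Br(K)$.

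Suppose $\partial_J(\zeta)=\partial_{J'}(\zeta')$. This class is killed by $d_{J\cup J'}$, so it comes from some $\zeta''\in H^1(K,M_{J\cup J'})$. The group $\tilde M_{J\cup J'}$ is a Levi subgroup of $\tilde M_J$ and of $\tilde M_{J'}$. By injectivity $\zeta''$ maps to $\zeta$ and to $\zeta'$. Hence they define the same $G_0$-torsor.
\end{proof}

For $E_8$, take $J=\{j\}$ with $n_j=5$. A division algebra of degree $5$ over $K=\kappa(s)$ gives an anisotropic form of $M_J$, and so an anisotropic group of type $E_8$ over $\kappa(s,\pi)$.

For a reductive group $H$ over a complete discretely valued field $L$, let $N(H)$ be the subgroup of $H(L)$ generated by the images of the $L$-points of quasi-trivial tori under homomorphisms to $H$. It is open and normal. Suppose $H$ is of inner type and the order of its Weyl group divides $|W|$. Then the $|W|$-th power of a regular semisimple element is a norm from the splitting field of its torus. So $H(L)/N(H)$ is killed by $|W|$.

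\begin{lemma}\label{tori}
Let $K\supset\kappa$ be a local field, $L=K((\pi))$ and $G$ the twist of $G_0$ by a torsor over $L$ split by an unramified extension. Then $N(G)=G(L)$.
\end{lemma}

\begin{proof}
The group $G(L)$ is generated by its parahoric subgroups (\cite[5.2]{BT2}). Every element in the pro-unipotent radical of such a subgroup is a $|W|$-th power, and tori lift from the reductive quotient $M$. So it is enough to show that $N(M)=M(K)$. The group $M$ is of inner type. Unipotent elements have $p$-power order, so we may replace $M$ by a minimal Levi subgroup. Passing to a central extension by a split torus, we may assume that its derived group is $\prod SL_1(D_i)$, with $D_i$ division algebras of degree prime to $p$, and that the quotient $C$ is a split torus.

The group $SL_1(D_i)(K)$ is generated by a pro-$p$ group and the elements of norm $1$ in an unramified maximal subfield. By Hilbert's Theorem 90 it lies in $N(M)$. Let $m$ be the lcm of the degrees of the $D_i$ and $\varpi$ a parameter of $K$. Let $K_1$ be either the unramified extension of degree $m$ or $K(\varpi^{1/m})$. Each $D_i$ has a maximal subfield contained in $K_1$, and these define a maximal torus of $M$. Every cocharacter of $C$ lifts to a cocharacter of this torus whose image in each $PGL_1(D_i)$ is a multiple of the coweight given by the embedding of the subfield in $K_1$. Such a lift is defined over $K_1$. Hence the image of $N(M)$ contains $N_{K_1/K}(C(K_1))$. The two norm groups generate $C(K)$.
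\end{proof}

\begin{prop}\label{semiglobal}
Let $L$ be the function field of a smooth projective geometrically integral curve over a local field containing $\kappa$. Let $P$, $P'$ be $G_0$-torsors over $L$ split by a finite extension of $\kappa$. If $R(P)=R(P')$ over the completion of $L$ at every divisorial valuation, then $P\simeq P'$.
\end{prop}

\begin{proof}
Let $G=Aut(P)$ and $V=Isom(P,P')$. By (\ref{complete}), $V$ has points over all these completions. Since $p$ does not divide $|W|$, by (\cite[Theorem 4.4]{GP2}), $V$ has points over all the fields $L_x$ and $L_U$ of some patching of a model. So $V$ is given by a double coset in
$$\textstyle\prod G(L_x)\backslash\prod G(L_\wp)/\prod G(L_U),$$
where $\wp$ runs over the branches (\cite[Corollary 3.6]{HHK}). The trivial double coset contains a neighbourhood of $1$ (\cite[Proposition 3.7(1) and proof of Theorem 4.4]{GP1}). It remains to see that $G(L_x)$ is dense in the product of the $G(L_\wp)$ over the branches at $x$.

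Quasi-trivial tori satisfy weak approximation. So the closure of $G(L_x)$ contains the images of the $L_\wp$-points of quasi-trivial tori mapping to $G$ over $L_x$, and in particular it is open. The variety of maximal tori is rational, so every maximal torus over $L_\wp$ is conjugate to one defined over $L_x$ by an element close to $1$. Hence the closure contains $\prod N(G_{L_\wp})$, and (\ref{tori}) applies.
\end{proof}

\section{Polygons}\label{polygons}

From here to the end of \S\ref{patching}, $F$ is the function field of a smooth projective geometrically integral surface $S$ over $\kappa$, and $P$, $P'$ are $G_0$-torsors over $F$ with $R(P)=R(P')$. Let $G=Aut(P)$ and $V=Isom(P,P')$. By (\cite{dJHS}), there is an extension $\kappa'/\kappa$ of degree $n\geq3$ which splits $P$ and $P'$. Let $\sigma$ be a generator of its Galois group. For a ring $B$ we write $B'=B\otimes_\kappa\kappa'$.

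\begin{lemma}\label{pencil}
The field $F$ is the function field of a smooth projective geometrically integral curve $X$ over $k=\kappa(t)$ such that $P$ and $P'$ are trivial over the completion $F_x$ at every closed point $x$ of $X$.
\end{lemma}

\begin{proof}
The class $R(P)$ comes from the cohomology of the complement of a hypersurface section, with reduced support $\Delta$. By (\cite{Po}) there is a smooth ample curve, linearly equivalent to a multiple of this section, which avoids the singular points of $\Delta$ and contains none of its components. Let $X$ be the generic member of the pencil they span. The centre on $S$ of a closed point $x$ of $X$ is either outside $\Delta$ or a smooth closed point of $\Delta$. In the first case $R(P)$ vanishes over $F_x$, as $k(x)$ is a global field. In the second case the complement of $\Delta$ in the henselization of $S$ has trivial $H^3$ by the Gysin sequence, so again $R(P)$ vanishes over $F_x$. Now apply (\ref{complete}).
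\end{proof}

We extend $P$ and $P'$, and so $G$ and $V$, to $X$. The torsors are trivial over each completed local ring $\hat O_x$. By (\ref{semiglobal}), $V(k_\nu(X))\neq\emptyset$ for every place $\nu$ of $k$. For almost all $\nu$ the torsors extend to a proper model of $X$ over $\hat O_\nu$, and then they are trivial over $k_\nu(X)$, again by (\ref{semiglobal}). We call the remaining places {\it bad}. By Greenberg's approximation theorem, in these statements $k_\nu$ can be replaced by a finite separable extension $k_1$ of $k$ contained in $k_\nu$.

Let $A_0=\{f\in\kappa'[u]\mid f(1)=\sigma f(0)\}$. Over $\kappa'$, the curve $\Spec A_0$ is a cycle of $n$ affine lines. Let $\alpha$ generate $\kappa'/\kappa$ and $a=(\alpha,\alpha^2)$. No three conjugates of $a$ are collinear. So $u\mapsto(1-u)a+u\sigma(a)$ embeds a neighbourhood $Z_0$ of the node of $\Spec A_0$ as a closed subscheme of an affine open set $Z\subset\A^2_\kappa$. Let $I$ be its ideal.

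A second point $b$ of this kind, not conjugate to $a$, gives a polygon with vertices $a,b,\sigma a,\sigma b,\dots$ and similarly a pair $\tilde Z_0\subset\tilde Z$ with ideal $\tilde I$. After shrinking $\tilde Z$ around the vertices, there is a morphism of pairs $\tilde Z\to Z$ which maps the side $[a,b]$ to $[a,\sigma a]$ and contracts the side $[b,\sigma a]$. One branch is contracted at each vertex. Hence, \'etale locally on $\tilde Z_0$, the map $\tilde Z_0\to Z_0$ factors through a smooth curve.

Let $\sA$ be the $I$-adic completion of $\kappa[Z]$. Since $Z$ is smooth and $Z_0$ is geometrically connected, $\sA\otimes\kappa_m$ is a regular domain for all $m$. For a place $\nu$ of $k$ with parameter $t_\nu$, let
$$\sO_\nu=(\sA\otimes\kappa(\nu))[[t_\nu]].$$
Let $\sR_\nu$ be the localization of $\sO_\nu[1/t_\nu]$ at the elements congruent to $1$ modulo $I$, and $\sK_\nu$ its $I$-adic completion. Thus $\sR_\nu$ is the union of the rings $\sO_\nu[1/h]$ with $h$ congruent to a power of $t_\nu$ modulo $I$. The aim of this section is the following.

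\begin{prop}\label{lifts}
There exists $\gamma\in V(A_0\otimes F)$ with the following properties.

i) For every closed point $x$ of $X$ there is $q_x\in V(\kappa[Z]\otimes F_x)$ congruent to $\gamma$ modulo $I$.

ii) For every place $\nu$ of $k$ there are an \'etale $k[Z]$-algebra $B$, a $k[Z]$-homomorphism $B\to\sR_\nu$ and $q_\nu\in V(B\otimes_kF)$ congruent to $\gamma$ modulo $I$.
\end{prop}

For an $F$-algebra $B$ we identify $V(B')$ with $G_0(B')$. Then $\sigma$ acts by $\sigma^*(g)=c'\sigma(g)c^{-1}$, where $c,c'\in G_0(F')$ are the values at $\sigma$ of cocycles defining $P$, $P'$. For $s\in\St(F')$ put $N(s)=s\,\sigma(s)\cdots\sigma^{n-1}(s)$. By (K1), we can lift $c$, $c'$ to elements of $\St(F')$, denoted by the same letters, with $N(c)=N(c')\in K_2(F')$. Then $\sigma^*$ lifts to an action of $\Gal(\kappa'/\kappa)$ on $\St(B')$. If $L\supset F$ is a field, by (K2), every point of $V(L)$ lifts to a fixed point in $\St(L')$.

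A {\it path} over $B$ is an element $s\in\St(B'[u])$ with $s(1)=\sigma^*s(0)$. Let $\rho(u)=3u^2-2u^3$. The image of $s(\rho(u))$ is a point of $V(A_0\otimes B)$, which we call the {\it polygon} of $s$.

\begin{lemma}\label{word}
Let $L\supset F$ be a field over which $P$ and $P'$ are trivial and $B$ a polynomial ring over $L$. The restriction to $Z_0$ of the polygon of any path over $B$ lifts to $V(\kappa[Z]\otimes B)$.
\end{lemma}

\begin{proof}
In $\St(L')$ we have $c=\epsilon\, d^{-1}\sigma(d)$ and $c'=\epsilon'd'^{-1}\sigma(d')$ with $\epsilon,\epsilon'\in K_2(L')$ of the same norm. By (K2), we may change $d'$ so that $\epsilon=\epsilon'$. The bijection $s\mapsto d'sd^{-1}$ then turns $\sigma^*$ into $\sigma$. So we assume that $V=G_0$ and $s(1)=\sigma s(0)$.

Write $s(0)=\prod x_{\alpha_j}(f_j)$ and put $s_0=\prod x_{\alpha_j}((1-u)f_j+u\sigma f_j)$. Then $s_0^{-1}s$ is trivial in $\St(B'[u]/J)$, where $J=(u(1-u))$. So its image lies in $\El(B'[u],J)$. Since $\rho(1-\rho)\in J^2$, after the substitution of $\rho$ this image is a product of elements of the groups $x_\alpha(J)$. As $J\subset A_0\otimes B$, the polygon of $s$ lies in $\El(A_0\otimes B)$, and we lift its parameters.
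\end{proof}

Fix a closed point $x_0$ of $X$. Choose nowhere vanishing null vectors $e_i\in\g(\hat O_{x_0})$ and $\phi_i\in F$ such that the polar parts $\phi_ie_i$ span $H^1(X,\g)$. Put $\w_0(a)=\prod\exp(a_i\phi_ie_i)$. Regluing the trivial torsor by $\w_0(a)$ gives a morphism from an affine space to the stack $Bun_G$ of $G$-torsors on $X$. It is smooth at $a=0$.

\begin{proof}[Proof of (\ref{lifts})]
For a word $s=\prod x_{\alpha_j}(f_j)$, put $s[u]=\prod x_{\alpha_j}(uf_j)$. Fix words for $c$ and $c'$, so that $\sigma^*s$ is a word. For any words $r_i$ over $B'[u]$ and any $b_i\in B'[u]$, the product
\begin{equation}\label{path}
s[1-u]\cdot(\sigma^*s)[u]\cdot\prod r_i\,x_{\beta_i}(u(1-u)b_i)\,r_i^{-1}
\end{equation}
is a path over $B$. If $s$ is fixed by $\sigma^*$, the product of the first two factors equals $s$ at $u=0$ and $u=1$. So we can choose the last factor to make (\ref{path}) the constant path $s$.

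For each bad $\nu$ we do this with a fixed lift of a point $g_\nu\in V(k_1(X))$, where $k_1\subset k_\nu$. Inserting letters with parameter $0$, we give these finitely many expressions the same shape. We now let all their coefficients vary in a large finite dimensional $k$-subspace of $F'$. This gives an affine space $T$ over $k$ and a path over $F[T]$. Its polygon $\gamma_\lambda$, $\lambda\in T$, is the constant $g_\nu$ at some point $\lambda_\nu\in T(k_1)$ for each bad $\nu$. We take $\gamma=\gamma_\lambda$, with $\lambda\in T(k)$ sufficiently close to $\lambda_\nu$ in $T(k_\nu)$ for all bad $\nu$.

By (\ref{word}), i) holds, and ii) holds with $B=k_1[Z]$ if $\nu$ is not bad. Let $\nu$ be bad. Let $\Theta_0\subset X$ be a finite set outside which the family $\gamma_\lambda$ is regular. For $x\in\Theta_0$, (\ref{word}) gives a lift $q_x(\lambda)$ over $F_x[T]$. Multiplying it on the right by $q_x(\lambda_\nu)^{-1}g_\nu$, which is $1$ modulo $I$, we get a lift over $k_1\otimes F_x[T]$ equal to $g_\nu$ at $\lambda_\nu$. Regluing $V$ by these lifts gives a family of torsors on $X$ with base $(T\times Z)_{k_1}$. It has a section over the closed subscheme $C=(T\times Z_0)\cup(\lambda_\nu\times Z)$.

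The scheme of pairs consisting of a point $a$ and an isomorphism from the torsor defined by $\w_0(a)$ to this family is affine over $(T\times Z)_{k_1}$. It is smooth along the section over $C$ with $a=0$. By (\cite{El}), this section extends to an affine \'etale neighbourhood $M$ of $C$. Hence $\gamma_\lambda$ lifts to a point of $V(k_1[M]\otimes_kF)$. By (\ref{newton}) with $O=\sO_\nu$ and $h=t_\nu$, for $\lambda$ close to $\lambda_\nu$ the fibre $M_\lambda$ has an $\sO_\nu[1/t_\nu]$-point close to the given point of $M_{\lambda_\nu}$. By the uniqueness in (\ref{newton}), it agrees modulo $I$ with the given section over $\lambda\times Z_0$. We take for $\Spec B$ an affine neighbourhood of this section in $M_\lambda$ which contains no other point above $Z_0$.
\end{proof}

\section{Loops which are regular on a polygon}\label{loops}

The next result compares the lifts in i) and ii) of (\ref{lifts}).

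\begin{prop}\label{absorb}
Let $K\supset\kappa$ be an infinite field and $B$ an \'etale $K[Z]$-algebra. Let $\mu\in G_0(B((z)))$ be such that its image modulo $I$ lies in $G_0((B/I)[[z]])$. After inverting an element of $1+IB$, we have
$$\mu\in\El(\tilde B[z^{-1}],\tilde I)\cdot G_0(\tilde B[[z]]),\qquad\text{where }\tilde B=B\otimes_{\kappa[Z]}\kappa[\tilde Z].$$
\end{prop}

\begin{proof}
The Birkhoff big cell of the loop group is open (\cite{Fa}), and $\mu$ maps $\Spec B/I$ into it. So, after inverting an element of $1+IB$, we may assume that $\mu\in G_0(B[s])$ with $s=z^{-1}$, $\mu(0)=1$ and $\mu\equiv1$ modulo $I$.

We first reduce to $SL_5$ by the stability argument of (\cite{Ste}). Let $D$ be the ring of pairs of elements of $B[s]$ congruent modulo $I$. It is of finite type over $K$ and of dimension at most $3$. Let $H\supset H_1$ be consecutive terms of the chain $E_8\supset E_7\supset E_6\supset D_5\supset A_4$. The deleted node is an end of the diagram of $H$, and also an end of a subdiagram of type $A_4$. Consider the corresponding fundamental representation, with highest weight vector $v$. The $SL_5$ of this subdiagram acts by its standard representation on five weight coordinates, the first being the highest one. The orbit of the line of $v$ has exactly one Schubert cell in each codimension $0$, $1$, $2$. So on this orbit the first three coordinates have common zeros only in codimension at least $3$.

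Let $g\in H(D)$ and translate it by a general element of $H(K)$. By Kleiman's theorem, the common zeros of these coordinates of $gv$ are finite in number, and none of them lies on $\Spec(B/I)[s]$, which has dimension at most $2$. We remove them by inverting an element of $1+IB$. The five coordinates now form a unimodular vector, which elementary matrices take to $(1,0,0,0,0)$ since $\dim D\leq3$. Then $g$ lies in the parabolic big cell with Levi component in $H_1(D)$. Applying this repeatedly to $(1,\mu)\in G_0(D)$, we get $\mu=\epsilon m$ with $\epsilon\in\El(B[s],I)$ and $m\in SL_5(B[s])$ congruent to $1$ modulo $I$. Since $m(0)=\epsilon(0)^{-1}$, we may assume that $m(0)=1$.

Thus $m$ has a class in $NK_1(B,I)$. As $B$ is regular, this class comes from $NK_2(B/I)$. On reduced rings, $NK_2$ is injective for faithfully flat \'etale extensions (\cite[Theorem 1.2]{vdK}). The map $B/I\to\tilde B/\tilde I$ factors \'etale locally through a regular ring, so it induces $0$ on $NK_2$. Hence $m$ is trivial in $K_1(\tilde B[s],\tilde I)$. Since $\dim\tilde B[s]\leq3$, injective stability (\cite{Va1}) shows that $m$ lies in the relative elementary subgroup of $SL_5(\tilde B[s])$.
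\end{proof}

\section{Flows on Hecke modifications}\label{flows}

Let $\Theta$ be a nonempty finite set of closed points of $X$, and let $(f,a)$ be coordinates on $\A^{r_1}\times\A^{r_2}$. Suppose we are given, for each $x\in\Theta$, a product $\mu_x(f,a)$ of {\it letters} $\exp(l\phi e)$. Here $l$ is a linear form in $(f,a)$, $\phi\in F$, and $e\in\g(\hat O_x)$ is a nowhere vanishing null vector. We assume that $\mu_x(f,0)=1$, and that each $a_i$ occurs in exactly one letter of one $\mu_x$, with coefficient $1$.

Let $\Sigma=N\Theta$. We take $N$ so large that $H^0(X,\g(-\Sigma))=0$ and that, for each letter,
\begin{equation}\label{jet}
\exp\Big(\frac{\tau v}{1+\tau\psi}\Big)\in\exp(\tau\phi e)\,G(\hat O_x)
\end{equation}
whenever $\tau$ is nilpotent, $v$ is null, and $v\equiv\phi e$, $\psi\equiv0$ modulo $z^N$. This is meant over any ring of coefficients.

We shall choose a divisor $D$, \'etale over $k$ and disjoint from $\Theta$. At each of its points $x_j$ we choose a parameter $z_j$ and a nonvanishing null germ $e_j$ of $\g$. Let $P_1$ be the trivial torsor reglued by the elements $\exp(-e_j/z_j)$. The trivial torsor is then a Hecke modification of $P_1$ along $D$ of type $\theta^\vee$, the highest coroot.

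Let $\sH$ be the smooth variety of pairs $(\chi,\sE')$, where $\chi\in1+H^0(X,O(D-\Sigma))$ is such that $D_\chi=\mathrm{div}(\chi)+D$ is \'etale, and $\sE'$ is a modification of $P_1$ of type $\theta^\vee$ along $D_\chi$. Let $h_0\in\sH$ be given by $\chi=1$ and the trivial torsor. We replace $\sH$ by an affine neighbourhood of $h_0$, and put $\sB=\A^{r_1}\times\A^{r_2}\times\sH$ and $b_0=(0,0,h_0)$. For $b\in\sB$, let $\sE_b$ be $\sE'$ reglued by the $\mu_x(f,a)$. It is trivialized outside $\Theta\cup D\cup D_\chi$.

Let $Y_0$ be the scheme of points of $\sH$ together with an isomorphism from $\sE'$ to the trivial torsor, and $\TT$ its tangent space at the obvious point $y_0$ above $h_0$. Let
$$Q_j=\{\,[e_j,w]/z_j+c\,e_j/z_j^2\,\}$$
be the space of such polar parts at $x_j$, with $w\in\g$ and $c$ a scalar, and let $\ell_j$ be the linear form $(e_j,w)-c$ on it. By (\ref{Ad}), the deformations of $\sE'$ with fixed pole form the kernel of $\ell_j$, and moving the pole gives $e_j/z_j^2$. So $\TT$ is the space of pairs $(w,\psi)$, where $w$ is a rational section of $\g$, regular outside $D$ and with polar parts in the $Q_j$, and $\psi\in H^0(O(D-\Sigma))$ has polar parts $\ell_j(w)/z_j$.

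A {\it flow} consists of a finite separable extension $k_1/k$, an \'etale neighbourhood $\sB_1$ of $b_0$ in $\sB_{k_1}$, a null section $v$ of $\g$ and a function $\psi$ on $X\times\sB_1$, both regular outside $\Theta\cup D\cup D_\chi$, such that for nilpotent $\tau$ the element
$$u_\tau=\exp\Big(\frac{\tau v}{1+\tau\psi}\Big)$$
carries $\sE_b$ isomorphically to $\sE_{b(\tau)}$. Here $b(\tau)\in\sB$ has the same $f$ as $b$, and $\chi$ is replaced by $\chi(1+\tau\psi)$. The flow has {\it type} $i\geq 1$ if it adds $\tau$ to $a_i$ and fixes the other coordinates of $a$. It has {\it type} $0$ if it fixes $a$ and $(v,\psi)$ is constant along $\A^{r_1}\times\{(0,h_0)\}$. This constant is then a vector of $\TT\otimes k_1$.

\begin{prop}\label{span}
One can choose $D$ and the $e_j$ such that

i) the morphism $\sH\to Bun_G$ is smooth at $h_0$,

ii) there is a flow of type $i$ for $1\leq i\leq r_2$,

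iii) the vectors of the flows of type $0$ span $\TT\otimes k^{sep}$.
\end{prop}

\begin{proof}
{\it Step 1. Null sections.} Since $G$ splits over $F'$, the null lines in $\g\otimes F'$ form a rational variety. By weak approximation we find finitely many null line subbundles $L_i$ of $\g$ on $X_{\kappa'}$ and rational sections $v_i$ of $L_i$, permuted freely by $\sigma$, with the following properties.

(a) For each coordinate of $a$, with letter $\exp(l\phi e)$ at $x$, some $v_i$ is congruent to $\phi e$ modulo $z^N$ above $x$ and is regular at the other points of $\Theta$. The remaining $v_i$, apart from the conjugates of these, are said to be of type $0$. They are regular and nowhere zero along $\Theta$, and their images span $H^0(\g/\g(-\Sigma))$.

(b) The $L_i$ are pairwise opposite outside a finite set. Those of type $0$ span every fibre of $\g$, even if one of them is omitted.

(c) Outside $\Theta$ the divisor of $v_i$ is $Z_i-2D_i$, with $Z_i$ and $D_i$ effective and disjoint. The divisors $Z_i+D_i$ are pairwise disjoint. Each $D_i$ is \'etale over $k$, avoids the finite set in (b), and satisfies $\deg D_i>\deg\omega(\Sigma)$ and $H^1(L_i(D_i-\Sigma))=0$. Here $\omega$ is the canonical bundle.

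\noindent Indeed one first chooses the $L_i$, then $D_i$ of large degree, and then a general section of $L_i(2D_i)$ with the prescribed jet along $\Theta$.

Near a point of $D_i$ we choose an $SL_2$ in which $v_i=z^{-2}\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, and put $e=\left(\begin{smallmatrix}-z&-1\\z^2&z\end{smallmatrix}\right)$. Then $(e,v_i)=1$ and $\Ad(\exp(e/z))v_i=\left(\begin{smallmatrix}0&0\\-1&0\end{smallmatrix}\right)$. We make these choices compatibly with $\sigma$, so that they descend to $X$, and include them among the $(x_j,e_j)$. Thus along $D_i$ the section $v_i$ is regular and nonzero in $\ad P_1$.

\smallskip
{\it Step 2. Further poles.} Let $\sC_i$ be the sheaf of first order deformations of the pair $(L_i,v_i)$ with fixed jet along $\Theta$, taken in $\ad P_1$ near $D_i$ and in $\g$ elsewhere. Pairs consisting of a null line and a vector in it form a smooth scheme over $X$, so $\sC_i$ is a vector bundle. It is a sheaf of rational sections of $\g$ with generic fibre $[\g,v_i]$. It contains $L_i(2D_i-\Sigma)$, and it equals $[\g,v_i](-\Sigma)$ wherever $v_i$ is regular and nonzero. Put
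$$\Lambda_i=H^0(\omega\otimes(\sC_i\cap\g)^\vee)\oplus H^0(\omega(\Sigma)).$$
An element $(\varphi_i,\vartheta_i)\in\Lambda_i$ defines a rational section $B_i$ of $\g^\vee\otimes\omega$ by
$$B_i(e)=\varphi_i([e,v_i])+\vartheta_i\cdot(e,v_i).$$

Consider geometric pairs $(x,e)$, with $x$ outside $\Theta$ and all $Z_i+D_i$, and $e\in\g_x$ null and opposite to all $v_i(x)$. Each pair imposes the following linear conditions.

(S1) On $\varphi\in H^0(\g^\vee\otimes\omega)$: $\varphi(e)=0$.

(S2) On each $\Lambda_i$: $B_i(e)=0$.

(S3) On the sum of the $\Lambda_i$ of type $0$: $\sum c_iB_i(e)=0$ whenever $\sum c_i[e,v_i(x)]=0$.

\noindent These spaces have finite dimension. So there is a finite Galois stable set of separable pairs, with distinct points $x$, such that each condition holds for the generic pair as soon as it holds on this set. We choose three such sets $J_1,J_2,J_3$ over disjoint sets of points and extend their vectors to null germs. With the $D_i$ they make up $D$.

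Since $e_j/z_j$ lies in the kernel of $\ell_j$, Serre duality and (S1) show that the tangent space of $\sH$ maps onto $H^1(X,\g)$. This proves i). From now on we work over $k^{sep}$.

\smallskip
{\it Step 3. Construction of flows.} On an \'etale neighbourhood of $b_0$ the divisor $D_\chi$ splits into sections, again written $z_j=0$. All modifications of type $\theta^\vee$ are conjugate. So we may assume that $\sE'$ is $P_1$ modified by $\exp(e_j/z_j)$, for null germs $e_j$ of $\ad P_1$ extending the given ones. For scalars $c=(c_j)$, let $P_c$ be $P_1$ modified by the $\exp(c_je_j/z_j)$ and reglued at $x\in\Theta$ by an element $\Pi_x$. We take $\Pi_x=\mu_x(f,a)$, with one exception: if $v_i$ belongs to a letter at $x$ as in (a), then $\Pi_x$ is the product of the preceding letters of $\mu_x$.

Let $\sN_i$ be the scheme over this neighbourhood which parametrizes
\begin{itemize}
\item scalars $c$;
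\item a null line subbundle $L\subset\ad P_c$ with a section $v$, regular outside $\Theta$ and opposite to $e_j$ along $z_j=0$, such that $(L,v)$ has the same jet along $\Theta$, in the frames $\Pi_x$, as $(L_i,v_i)$;
\item a function $\psi\in H^0(O(D_\chi-\Sigma))$ with polar parts $c_j(c_j-1)(e_j,v)/z_j$.
\end{itemize}
It has a base point above $b_0$, given by $(L_i,v_i)$, $\psi=0$, $c_j=0$ on $D_i$ and $c_j=1$ at the other poles.

Every local section of $\sN_i$ gives a flow. At $\Theta$ this follows from (\ref{jet}) and the regularity of $v$ in the frame $\mu_x$ at the other points. At a pole we compute in the $SL_2$ generated by $e=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $\Ad(\exp(-ce/z))v$, dropping the index $j$. With $\beta=(e,v)$ and $M=z\exp(e/z)$ we have
$$v=\beta\begin{pmatrix}c/z&-c^2/z^2\\1&-c/z\end{pmatrix},\qquad
(\psi+v)M=\begin{pmatrix}z\psi+\beta c&\psi-\beta c(c-1)/z\\ \beta z&z\psi+\beta-\beta c\end{pmatrix}.$$
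The last matrix is regular, and
$$u_\tau\exp(e/z)=\frac{M+\tau(\psi+v)M}{z+\tau z\psi}.$$
The numerator has a unit entry and determinant $(z+\tau z\psi)^2$. So this is a modification of type $\theta^\vee$ along $z+\tau z\psi=0$, as required.

\smallskip
{\it Step 4. Smoothness.} The obstructions to deforming $(L,v)$ and $\psi$ lie in $H^1(\sC_i)$ and $H^1(O(-\Sigma))$. At the base point, varying $c_j$ changes them by the classes of the polar parts
$$\big([e_j,v_i]/z_j,\ \pm(e_j,v_i)/z_j\big),$$
with the sign $-$ on $D_i$ and $+$ elsewhere. We claim that for each $s\in\{1,2,3\}$ the poles in $D_i\cup J_s$ already span $H^1(\sC_i)\oplus H^1(O(-\Sigma))$. Let $(\varphi_i,\vartheta_i)$ be a linear form vanishing on these classes. It lies in $\Lambda_i$, and by (S2) we have $B_i=0$ identically. At a point of $D_i$ we then get $2\vartheta_i\cdot(e_j,v_i)=0$. So $\vartheta_i$ vanishes on $D_i$, and by (c) it is zero. Hence $\varphi_i=0$, which proves the claim.

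Thus $\sN_i$ is smooth over $\sB$ at its base point. This proves ii). Let $v_i$ be of type $0$ and $\sN_i^0$ a connected smooth neighbourhood of the base point in the fibre above $b_0$, along which $\sN_i$ is smooth. The scheme $\sN_i$ can be taken to be constant along $\A^{r_1}\times\{(0,h_0)\}$, and a constant section there extends to an \'etale neighbourhood of $b_0$. So every point of $\sN_i^0$ is the vector of a flow of type $0$.

\smallskip
{\it Step 5. Spanning.} From now on all $v_i$ are of type $0$. Let $\eta$ be a linear form on $\TT$ vanishing on the images of all the $\sN_i^0$. Let $\TT_0\subset\TT$ be the subspace where $w$ vanishes along $\Sigma$. By (a), the $v_i$ span $\TT/\TT_0$, so it is enough to show that $\eta$ vanishes on $\TT_0$. This space embeds in $\bigoplus Q_j$. We extend $\eta|_{\TT_0}$ to a form $\sum\eta_j$ on $\bigoplus Q_j$.

The tangent space of $\sN_i^0$ at the base point maps to the kernel of $\eta$ in $\TT_0$. It contains every pair $(w,\psi)$ where $w$ is a section of $\sC_i\cap\g$ with polar parts $\alpha_j[e_j,v_i]/z_j$ at the poles outside $D_i$, and $\psi\in H^0(O(D-D_i-\Sigma))$ has polar parts $\alpha_j(e_j,v_i)/z_j$. By Serre duality there is $(\varphi_i,\vartheta_i)\in\Lambda_i$ with
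$$\eta_j([e_j,v_i]/z_j)=\mathrm{Res}_{x_j}\big(B_i(e_j)/z_j\big)\qquad\text{for all }x_j\notin D_i.$$
So (S3) holds on $J_1$, and hence for the generic pair. The null vectors span $\g$, and so do the $v_i$. Therefore $B(e,\sum c_iv_i)=\sum c_iB_i(e)$ is a well defined bilinear form on the generic fibre of $\g$, and it satisfies the hypothesis of (\ref{bilinear}). Write $B(e,w)=\varphi([e,w])+\vartheta\cdot(e,w)$.

By (a), (b) and (c), at each point of $X$ the fibre of $\g$ is spanned by those $v_i$ which are regular and nonzero there. For these $i$ the section $B_i$ of $\g^\vee\otimes\omega(\Sigma)$ is regular at that point. Hence $\varphi$ and $\vartheta$ are global sections of $\g^\vee\otimes\omega(\Sigma)$ and $\omega(\Sigma)$. By the residue theorem, the form $\sum_j\mathrm{Res}_{x_j}(\varphi(w)+\vartheta\,\ell_j(w)/z_j)$ vanishes on $\TT_0$. Subtracting it, we may assume that $\eta_j([e_j,v_i]/z_j)=0$ whenever $x_j\notin D_i$. By (b), $\eta_j$ is then a scalar multiple $\eta'_j$ of the coefficient of $e_j/z_j^2$.

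Fix $i$. For $x_j\in D_i$, by (c), some section of $L_i(2D_i-\Sigma)$ has a double pole at $x_j$ and no other double pole. It is tangent to $\sN_i^0$, so $\eta_j'=0$. At the other poles put $\alpha_j=c_j-1$. On $\sN_i^0$ we have $(v-v_i,\psi)\in\TT_0$, and (\ref{Ad}) gives the identity
$$\sum_{x_j\notin D_i}\eta'_j\,(e_j,v)(x_j)\,\alpha_j^2=0.$$
So the quadratic form $\sum\eta_j'(e_j,v_i)(x_j)\,d\alpha_j^2$ vanishes on the tangent space at the base point. Given $x_j\notin D_i$, two of the sets $J_s$ do not contain it. For each of them Step 4 gives a tangent vector with $d\alpha_j=1$ on which $dc$ is supported in $\{x_j\}\cup D_i\cup J_s$. Evaluating the polar form on these two vectors gives $\eta'_j=0$. Thus $\eta=0$, which proves iii).
\end{proof}

\section{Patching}\label{patching}

\begin{theorem}\label{regular}
There is a regular field extension $K/\kappa$ such that $V(K(S))\neq\emptyset$.
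\end{theorem}

\begin{proof}
{\it Step 1. Local points.} Let $\gamma$ be as in (\ref{lifts}). Regluing $V$ by the $q_x$ at the poles of $\gamma$ gives a $G$-torsor $\sP$ on $X\times_\kappa Z$, and $\gamma$ is a section of $\sP$ over $X\times Z_0$. The scheme of pairs consisting of a point $a$ and an isomorphism from the torsor defined by $\w_0(a)$ to $\sP$ is smooth over $k[Z]$ along $(0,\gamma)$. By spreading out and Hensel's lemma, it has an $\sO_\nu$-point lifting $(0,\gamma)$ for all $\nu$ outside a finite set $\Omega_0$.

Let $\nu\in\Omega_0$ and let $B$, $q_\nu$ be as in (\ref{lifts}). Then $q_\nu$ is a section of $\sP_B$ outside finitely many points $x$. Choose a regular formal section of $\sP$ at each of them and write it as $q_\nu\mu$. The group $G$ is split over $\hat O_x$. The completion of $B\otimes O_x$ is isomorphic over $\kappa[Z]$ to $(B\otimes k(x))[[z]]$, and $\mu$ is regular modulo $I$. So (\ref{absorb}) applies. We replace $(Z,Z_0)$ by $(\tilde Z,\tilde Z_0)$ and keep the notation $I$, $\sA$, $\sO_\nu$, $\sR_\nu$, $\sK_\nu$. Up to a regular factor, we then have
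$$\mu=\w(f)^{-1}\w(f+a)$$
for some word $\w$ in root subgroups, with $a\equiv0$ modulo $I$. Truncating the parameters changes only the regular factor. So we may take them in the tensor product of $\sR_\nu$ with a finite dimensional $k$-subspace of $F$.

We regard the coefficients of all these parameters as variables. Let $\mu_x(f,a)$ be the product over $\nu\in\Omega_0$ of the expressions $\w(f)^{-1}\w(f+a)$ obtained at $x$, multiplied by $\w_0$, with variables of its own, if $x=x_0$. We apply (\ref{span}) to these data. Let $Y$ be the affine $k[Z]$-scheme of pairs $(b,g)$, with $b\in\sB$ and $g:\sE_b\to\sP$ an isomorphism. It contains $Y_\gamma=\A^{r_1}\times Z_0$, given by $a=0$, $h_0$ and $g=\gamma$. We have shown that for {\it every} place $\nu$ there is $y_\nu\in Y(\sR_\nu)$ which lies in $Y_\gamma$ modulo $I$. If $\nu\notin\Omega_0$, only the variables of $\w_0$ are used, and the $f$-coordinate of $y_\nu$ can be chosen freely.

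By (\ref{span}) i), $Y$ is smooth over $\A^{r_1}\times\A^{r_2}\times Z$ along $Y_\gamma$. Its part over $Z_0$ with $a=0$ is $Y_0\times\A^{r_1}\times Z_0$. Choose a morphism $Y_0\to\TT$ which sends $y_0$ to $0$ and has the identity as derivative, and extend it to $\delta:Y\to\TT$. Put $\xi=(a,\delta):Y\to\A^d$. Shrinking $Y$ around $Y_\gamma$, we assume that $(f,\xi)$ is \'etale. The $y_\nu$ remain points of $Y$, since $I$ lies in the radical of $\sR_\nu$.

\smallskip
{\it Step 2. Choice of places and of $f$.} Choose $d$ flows over a common field $k_1$: one of each type $i\geq1$, and flows of type $0$ whose vectors form a basis of $\TT\otimes k_1$. Let $\Omega_1\supset\Omega_0$ be a finite set of places outside which all these data spread out. Choose distinct places $\nu_0,\dots,\nu_d$ outside $\Omega_1$ which split in $k_1$. Let $\Omega=\Omega_1\cup\{\nu_0,\dots,\nu_d\}$ and $U=\PP^1\setminus\Omega$. Let $\sO_U$ be the $I$-adic completion of $\sA\otimes\kappa[U]$.

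Write $y_\nu\in Y(\sO_\nu[1/h_\nu])$ with $h_\nu$ congruent to a positive power of $t_\nu$ modulo $I$. By Weierstrass preparation, $h_\nu$ defines a divisor on $\PP^1_\sA$ which is finite and flat over $\sA$. These divisors are disjoint for distinct $\nu$. The complement of $\nu_0$ in $\PP^1_\sA$ is affine. So there is a vector $f$ of rational functions on $\PP^1_\sA$, with poles only along $\nu_0$ and the divisors $h_\nu=0$ for $\nu\in\Omega_1$, which vanishes at $\nu_1,\dots,\nu_d$ and is $h_\nu$-adically as close as we like to $f(y_\nu)$ for $\nu\in\Omega_1$.

By (\ref{newton}), we can move each $y_\nu$, $\nu\in\Omega_1$, to a point with this $f$-coordinate and the same $\xi$. By uniqueness it still lies in $Y_\gamma$ modulo $I$. At $\nu_0$ we simply choose this $f$-coordinate. From now on $f$ is fixed. Over $\sO_U$, $\sK_\nu$ or $\sO_{\nu_j}$ with $j\geq1$, the points of $Y$ which lie in $Y_\gamma$ modulo $I$ correspond bijectively to the vectors $\xi\equiv0$ modulo $I$.

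\smallskip
{\it Step 3. Successive approximation.} We allow the following points of $Y(\sK_\nu)$ at $\nu\in\Omega$.

For $\nu\in\Omega_1\cup\{\nu_0\}$, we allow the points with $\xi\in\xi(y_\nu)+h_\nu^{N_1}I\sO_\nu^d$. By (\ref{newton}), for $N_1$ large they lie in $Y(\sR_\nu)$.

For $\nu=\nu_j$ with $j\geq1$, start with the point $(b,g)\in Y(\sO_\nu)$ given by any $\xi'\in I\sO_\nu^d$. Since $b\equiv b_0$ modulo $(I,t_\nu)$, it lifts to the \'etale neighbourhood of the $j$-th flow. For $\tau\in t_\nu^{-N_2}I\sO_\nu$ we allow the point $(b(\tau),gu_\tau^{-1})$. It is defined over $\sK_\nu$ because $\tau$ is nilpotent modulo each power of $I$.

We claim that, for $N_2$ large, some point of $Y(\sO_U)$ is allowed at every $\nu\in\Omega$. We have to solve equations between the coordinates $\xi$. They hold modulo $I$. Suppose they hold modulo $I^r$, and change the unknowns by elements of the $r$-th step of the $I$-adic filtration. Modulo $I^{r+1}$ the effect is linear, and a change of $\tau$ at $\nu_j$ acts through the derivative $\mathbf v_j$ of the $j$-th flow modulo $I$. So it is enough to show, with $A=\kappa[Z_0]$, that
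\begin{equation}\label{onto}
(A\otimes\kappa[U])^d\oplus\bigoplus_{\nu\in\Omega}t_\nu^{N_3}(\sO_\nu/I)^d\oplus\bigoplus_{j=1}^dt_{\nu_j}^{-N_2}(\sO_{\nu_j}/I)\,\mathbf v_j\longrightarrow\bigoplus_{\nu\in\Omega}(\sK_\nu/I)^d
\end{equation}
is surjective, for given $N_3$ and large $N_2$.

The vector $\mathbf v_j$ of the flow of type $i$ has the $i$-th basis vector as its $a$-component. That of a flow of type $0$ has $a$-component $0$ and a constant $\delta$-component in $\TT\otimes k_1$. So we can treat first the $a$-components and then the $\delta$-components. In each case the cokernel is the tensor product of $A$ with a quotient of $H^1$ of a vector bundle on $\PP^1_\kappa$. For $N_2$ large, by Serre duality, a linear form on this quotient is a vector of rational differentials on $\PP^1_\kappa$ which is orthogonal to the relevant components of the $\mathbf v_j$. These components form a basis over $k_1$. Hence (\ref{onto}) is surjective and the claim follows.

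\smallskip
{\it Step 4. Algebraicity.} Let $(b,g)\in Y(\sO_U)$ be the point just found. Through the trivialization of $\sE_b$, we regard $g$ as a rational section of $V$. Embed $V_F$ equivariantly in a representation of $G_F$. For a large integer $c$ the poles of $\chi$ and $\chi^cg$ are bounded by a fixed divisor of $X$. So their coefficients are regular functions on $Y$; we include them among the data spread out in Step 2.

The values of these functions lie in $\sO_U$, and in $\sR_\nu$ for $\nu\in\Omega_1\cup\{\nu_0\}$. At $\nu=\nu_j$ with $j\geq 1$, the formulas for $u_\tau$ and $\chi(1+\tau\psi)$ are rational in $\tau$. So the values lie in the intersection of $\sK_\nu$ with the field of fractions of $\sR_\nu$. By faithful flatness this intersection is $\sR_\nu$. Thus each value is a section of $O(\Delta)$ on the $I$-adic completion of $\PP^1_\sA$, for some divisor $\Delta$ finite and flat over $\sA$. By the theorem on formal functions it lies in $K(t)$, where $K$ is the field of fractions of $\sA$. Hence $g\in V(K(S))$. Since $\sA\otimes\kappa_m$ is a domain for all $m$, the extension $K/\kappa$ is regular.
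\end{proof}

\section{Rost injectivity}\label{final}

\begin{theorem}\label{main}
Let $F$ be the function field of a surface over a finite field $\kappa$ with char$(\kappa)>7$ and $G$ a strongly inner group of type $E$ over $F$. For $\zeta,\zeta'\in H^1(F,G)$ the following are equivalent.

i) $R_G(\zeta)=R_G(\zeta')$.

ii) $\zeta$ and $\zeta'$ agree over the completion of $F$ at every divisorial valuation.

iii) $\zeta$ and $\zeta'$ agree over $F\kappa_m$ for all sufficiently large $m$.

\noindent In particular a $G$-torsor has a zero-cycle of degree $1$ if and only if its Rost invariant vanishes.
\end{theorem}

\begin{proof}
We may assume that $\kappa$ is algebraically closed in $F$. Twisting gives a bijection $H^1(F,G)\to H^1(F,G_0)$ which translates the Rost invariant by a constant (\cite[Lemme 7]{Gi}). So we may assume that $\zeta$, $\zeta'$ are the classes of $G_0$-torsors $P$, $P'$. By (\cite{dJHS}), they are split by a constant extension.

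By (\ref{complete}), i) implies ii). By the Hasse principle for $H^3(F,\mu_{60}^{\otimes2})$ (\cite{Ka}), ii) implies i). By restriction and corestriction, iii) implies i).

Suppose i) holds. By (\ref{regular}), there is a geometrically integral $\kappa$-variety $T$ such that $P$ and $P'$ are isomorphic on a dense open subset of $T\times S$. The projection of this subset contains a dense open subset of $T$. By the Lang--Weil estimates, it has a $\kappa_m$-point for all large $m$. Specializing at such a point gives iii).

For the last assertion, apply iii) to two consecutive values of $m$; the converse follows by restriction and corestriction.
\end{proof}

\begin{theorem}\label{infinite}
Let $p>7$ and $F$ the function field of a surface over an infinite algebraic extension of $\mathbb F_p$. Let $G$ be a strongly inner group of type $E$ over $F$. Then $R_G$ is injective and $G$-torsors satisfy the Hasse principle with respect to divisorial valuations. In particular groups of type $E_8$ over $F$ are classified by their Rost invariant.
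\end{theorem}

\begin{proof}
The group $G$, two torsors and an equality between their Rost invariants are defined over the function field of a surface over a finite subfield $\kappa$. The ground field contains $\kappa_m$ for arbitrarily large $m$. So $R_G$ is injective by (\ref{main}).

Suppose a torsor is trivial at all divisorial valuations. Descend it to a finite subfield. Its Rost invariant has finitely many nonzero residues on a smooth projective model, and they vanish after enlarging the subfield. By (\cite{Ka}), the Rost invariant then vanishes, so the torsor is trivial. Finally, for $G_0$ of type $E_8$, the set $H^1(F,G_0)$ classifies the groups of this type.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} M. Brion and B. Fu, \textit{Minimal rational curves on wonderful group compactifications}, J. \'Ec. polytech. Math. {\bf 2} (2015), 153--170.

\bibitem{BT2} F. Bruhat and J. Tits, \textit{Groupes r\'eductifs sur un corps local II}, Publ. Math. IH\'ES {\bf 60} (1984), 5--184.

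\bibitem{BT3} F. Bruhat and J. Tits, \textit{Groupes alg\'ebriques sur un corps local III}, J. Fac. Sci. Univ. Tokyo {\bf 34} (1987), 671--698.

\bibitem{BS} M. Bruneaux and F. Scavia, \textit{Comb smoothing and local triviality of homogeneous spaces over a relative curve}, arXiv:2607.02014.

\bibitem{Ch} V. Chernousov, \textit{The kernel of the Rost invariant, Serre's Conjecture II and the Hasse principle for quasi-split groups $^{3,6}D_4$, $E_6$, $E_7$}, Math. Ann. {\bf 326} (2003), 297--330.

\bibitem{CT} J.-L. Colliot-Th\'el\`ene, \textit{Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces}, Invent. Math. {\bf 71} (1983), 1--20.

\bibitem{CTPS} J.-L. Colliot-Th\'el\`ene, R. Parimala and V. Suresh, \textit{Patching and local-global principles for homogeneous spaces over function fields of $p$-adic curves}, Comment. Math. Helv. {\bf 87} (2012), 1011--1033.

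\bibitem{dJHS} A. J. de Jong, X. He and J. Starr, \textit{Families of rationally simply connected varieties over surfaces and torsors for semisimple groups}, Publ. Math. IH\'ES {\bf 114} (2011), 1--85.

\bibitem{El} R. Elkik, \textit{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. {\bf 6} (1973), 553--603.

\bibitem{Fa} G. Faltings, \textit{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. {\bf 5} (2003), 41--68.

\bibitem{Ga} R. S. Garibaldi, \textit{The Rost invariant has trivial kernel for quasi-split groups of low rank}, Comment. Math. Helv. {\bf 76} (2001), 684--711.

\bibitem{Gi} P. Gille, \textit{Invariants cohomologiques de Rost en caract\'eristique positive}, $K$-Theory {\bf 21} (2000), 57--100.

\bibitem{GP1} P. Gille and R. Parimala, \textit{A local-global principle for twisted flag varieties}, arXiv:2301.07572.

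\bibitem{GP2} P. Gille and R. Parimala, \textit{Local-global principles for torsors over semiglobal fields}, arXiv:2406.17355.

\bibitem{GHS} T. Graber, J. Harris and J. Starr, \textit{Families of rationally connected varieties}, J. Amer. Math. Soc. {\bf 16} (2003), 57--67.

\bibitem{HHK} D. Harbater, J. Hartmann and D. Krashen, \textit{Local-global principles for torsors over arithmetic curves}, Amer. J. Math. {\bf 137} (2015), 1559--1612.

\bibitem{Ha} G. Harder, \textit{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. reine angew. Math. {\bf 274/275} (1975), 125--138.

\bibitem{Ka} K. Kato, \textit{A Hasse principle for two-dimensional global fields}, J. reine angew. Math. {\bf 366} (1986), 142--181.

\bibitem{KT} J. Koll\'ar and Z. Tian, \textit{Stable maps of curves and algebraic equivalence of 1-cycles}, arXiv:2302.07069.

\bibitem{PPS} R. Parimala, R. Preeti and V. Suresh, \textit{Local-global principle for reduced norms over function fields of $p$-adic curves}, Compos. Math. {\bf 154} (2018), 410--458.

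\bibitem{PS} R. Parimala and V. Suresh, \textit{Rost injectivity for classical groups over function fields of curves over local fields}, arXiv preprint (2024).

\bibitem{Po} B. Poonen, \textit{Bertini theorems over finite fields}, Ann. of Math. {\bf 160} (2004), 1099--1127.

\bibitem{Pr} R. Preeti, \textit{Classification theorems for Hermitian forms, the Rost kernel and Hasse principle over fields with $cd_2(k)\leq3$}, J. Algebra {\bf 385} (2013), 294--313.

\bibitem{Sta} J. Starr, \textit{Rationally simply connected varieties and pseudo algebraically closed fields}, arXiv:1704.02932.

\bibitem{Ste} M. R. Stein, \textit{Stability theorems for $K_1$, $K_2$ and related functors modeled on Chevalley groups}, Japan. J. Math. {\bf 4} (1978), 77--108.

\bibitem{Su} A. A. Suslin, \textit{Torsion in $K_2$ of fields}, $K$-Theory {\bf 1} (1987), 5--29.

\bibitem{Th} N. Q. Th\v{a}\'ng, \textit{On Galois cohomology of semisimple groups over local and global fields of positive characteristic}, Math. Z. {\bf 259} (2008), 457--467.

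\bibitem{vdK} W. van der Kallen, \textit{Descent for the $K$-theory of polynomial rings}, Math. Z. {\bf 191} (1986), 405--415.

\bibitem{Va1} L. N. Vaserstein, \textit{On the stabilization of the general linear group over a ring}, Math. USSR Sb. {\bf 8} (1969), 383--400.

\bibitem{Va2} L. N. Vaserstein, \textit{On normal subgroups of Chevalley groups over commutative rings}, T\^ohoku Math. J. {\bf 38} (1986), 219--230.

\end{thebibliography}
\end{document}
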